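\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\Ke}{K_7^{=}}
\newcommand{\Kv}{K_7^{\vee}}
\newcommand{\Km}{K_7^{-}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cS}{{\cal S}}
\newcommand{\bs}{\backslash}

\begin{document}
\centerline{\bf $K_7$ MINUS TWO EDGES IN LARGE 6-CONNECTED GRAPHS}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\bf ABSTRACT}
\medskip
\begin{quote}
We show that a sufficiently large $6$-connected graph either can be made planar
by deleting one vertex, or contains as a minor every graph with seven vertices
and at most nineteen edges. No bound on tree-width is assumed. This strengthens
the theorem of Kawarabayashi, Norin, Thomas and Wollan, in which the minor is $K_6$.
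\end{quote}

\section{Introduction}

All graphs are finite and simple, and $\bs$ denotes deletion. We call a graph
{\em apex} if deleting at most one vertex makes it planar. Apex graphs have no
$K_6$ minor, and J\o rgensen~\cite{Jor} proposed a partial converse.

\begin{conjecture}\label{con}
A $6$-connected graph that is not apex has a $K_6$ minor.
\end{conjecture}

Kawarabayashi, Norin, Thomas and Wollan proved this for sufficiently large graphs
of bounded tree-width~\cite{KNTW1}, and then for all sufficiently large
graphs~\cite{KNTW2}. We show that the same hypotheses force more. Let $K_t^-$ be
$K_t$ with one edge deleted. Let $\Ke$ and $\Kv$ be obtained from $K_7$ by deleting
two disjoint edges and two adjacent edges, respectively.

\begin{theorem}\label{main}
There is an integer $N$ such that every $6$-connected graph with at least $N$
vertices is apex or has both a $\Ke$ minor and a $\Kv$ minor.
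\end{theorem}

Each of $\Ke,\Kv$ has a $K_6$ minor. Hence Theorem~\ref{main} implies the main
theorems of~\cite{KNTW1,KNTW2}, and excluding either graph characterizes the large
$6$-connected apex graphs. Every graph with seven vertices and at most nineteen
edges is a subgraph of one of the two.

The theorem fails for $K_7$. Add one edge to a $5$-connected planar triangulation,
and then add a vertex adjacent to all others. The result is $6$-connected. It has
$4n-9$ edges, where $n$ is its order, and so is not apex. It has no $K_7$ minor,
because deleting two vertices makes it planar. Thus $\Km$ is the only graph on seven
vertices for which the question remains open; we have not been able to settle it.
Some lower bound on the order is necessary, since $K_{2,2,2,2}$ is $6$-connected,
is not apex, and has no $\Kv$ minor. We do not compute $N$, and
Conjecture~\ref{con} remains open for small graphs.

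The theorem of~\cite{KNTW2} has previously been extended by raising the connectivity
together with the order of the clique. Norin and Thomas announced that large
$t$-connected graphs with no $K_t$ minor become planar after deleting $t-5$ vertices
(see~\cite{KNTW2}), and Erginsoy~\cite{Erg} gave a proof for $t=7$. The graphs
$\Kv$ and $\Ke$ have been studied in connection with Hadwiger's conjecture:
excluding either one forces $6$-colorability, by Norin and Totschnig~\cite{NT} and
by Dvo\v r\'ak, Norin and Rahman~\cite{DNR}. The same is now known for
$\Km$~\cite{Erg2,KS}. The extremal theorems of~\cite{DNR,NT} require about $4n$ edges,
whereas a $6$-connected graph may have only $3n$.

As in~\cite{KNTW1,KNTW2}, the proof splits according to tree-width. If the tree-width
is bounded, we follow the plan of~\cite{KNTW1} and reduce to a long planar strip or
cylinder with at most three additional vertices. The minors are then described by
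short sequences of words. If the tree-width is large, the society theorem
of~\cite{KNTW2} supplies one of four configurations outside a large planar disk.
Three of them give both of our minors. The fourth, three crossed paths, cannot do so
by itself: it fits in the projective plane, where a graph on seven vertices has at
most eighteen edges. We show that this configuration can be improved unless the whole
graph is projective planar, which Euler's formula forbids.

Section~\ref{s:tools} collects tools. Section~\ref{s:lin} sets up linear
decompositions, and Sections~\ref{s:flat}--\ref{s:strip} treat bounded tree-width.
Sections~\ref{s:pat} and~\ref{s:three} deal with the four configurations, and
Section~\ref{s:wall} completes the proof. Results of~\cite{KNTW1,KNTW2} are numbered
as in the arXiv versions.

\section{Bridges and societies}\label{s:tools}

A {\em linkage} is a set $\cP$ of disjoint paths. One-vertex paths are allowed and are
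called {\em trivial}. A {\em $\cP$-path} is a non-trivial path whose ends, but no other
vertices and no edges, belong to members of $\cP$. A {\em $\cP$-bridge} of $G$ is a
$\cP$-path with one edge, or a component of $G\bs V(\cP)$ together with its edges to
$V(\cP)$. Its vertices in $V(\cP)$ are its {\em attachments}, and the others form its
{\em interior}. A bridge is {\em stable} if it attaches to at least two members of $\cP$.
The next lemma goes back to Tutte; compare~\cite[Lemma 2.1]{KNTW1}.

\begin{lemma}\label{tutte}
Every linkage in $G$ can be replaced by a linkage $\cP$ with the same pairs of ends and
the following property. If a $\cP$-bridge attaches to $P\in\cP$ and is not stable, then
there is a non-empty set $Y$ that contains no end of a member of $\cP$, has at most two
neighbors outside itself, and consists of vertices of $P$ and interior vertices of
bridges attaching to $P$.
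\end{lemma}

\begin{proof}
Choose $\cP$ to maximize the number of interior vertices of stable bridges. Let $B$ be
a bridge attaching only to $P$, with extreme attachments $u,v$. No internal vertex of
$uPv$ is an attachment of a stable bridge, since otherwise rerouting $uPv$ through $B$
would improve $\cP$. Let $xPy$ be the minimal subpath containing $uPv$ such that each of
$x,y$ is an end of $P$ or an attachment of a stable bridge. A bridge attaching to an
internal vertex of $xPy$ is not stable and, by the same argument, has all its
attachments in $xPy$. Let $Y$ consist of the internal vertices of $xPy$ and the
interiors of those bridges and of $B$. It is non-empty because $G$ is simple.
\end{proof}

Suppose the members of $\cP$ are oriented from left to right. A {\em twist} of $P,P'$
is a pair of disjoint $\cP$-paths from $P$ to $P'$ whose ends occur in opposite orders
on the two paths. A {\em tunnel} under $P$ consists of three $\cP$-paths $Q_0,Q_1,Q_2$
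as follows. Both ends of $Q_0$ lie on $P$. The paths $Q_1,Q_2$ start on $P$ strictly
between those ends, and finish on two different members of $\cP-\{P\}$. The three paths
are disjoint, except that $Q_1$ and $Q_2$ may start at the same vertex.

\begin{lemma}[{\cite[Lemmas 2.3 and 2.4]{KNTW1}}]\label{strip}
Let $P_1,\ldots,P_m$ be a linkage in $K$, where $P_i$ has distinct ends $u_i,v_i$.
Assume that all bridges are stable, that there is no twist or tunnel, and that no set of
at most three vertices separates another vertex from all the ends.

{\rm(a)} If every bridge attaches only to two consecutive paths, then $K$ can be drawn in
a disk with $u_1,\ldots,u_m,v_m,\ldots,v_1$ on the boundary in this order, and with $P_1$
and $P_m$ on the boundary.

{\rm(b)} If $m\ge5$ and every bridge attaches only to two cyclically consecutive paths,
then $K$ can be drawn in a cylinder with $u_1,\ldots,u_m$ in order on one boundary
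component and $v_1,\ldots,v_m$ in order on the other.
\end{lemma}

A {\em society} $(G,\Omega)$ is a graph with a cyclic order $\Omega$ on a subset
$V(\Omega)$ of its vertices. It is {\em rural} if $G$ has a drawing in a disk with
$V(\Omega)$ on the boundary in that order. It is {\em $k$-connected} if no set of fewer
than $k$ vertices separates another vertex from $V(\Omega)$. A {\em bump} is a
non-trivial path that meets $V(\Omega)$ precisely in its ends. A {\em cross} is a pair of
disjoint bumps whose ends alternate in $\Omega$; these ends are its {\em feet}.

\begin{theorem}[{\cite{GM9}; see \cite[Theorem 3.1]{KNTW2}}]\label{two}
Suppose that no set of at most three vertices separates two other vertices from
$V(\Omega)$. Then $(G,\Omega)$ is rural or has a cross.
\end{theorem}

\begin{theorem}[{\cite[Theorem 7.3]{KNTW1}}]\label{iso}
Let $G$ be drawn in a disk with at most $k$ vertices on the boundary, where $k\ge3$.
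If the sum of $\max\{6-\deg v,0\}$ over the other vertices is at most five, then
$|V(G)|\le k^2/2+3k/2-1$.
\end{theorem}

\section{Linear decompositions}\label{s:lin}

A {\em linear decomposition} of $G$ is a sequence $(W_0,\ldots,W_l)$ of vertex sets,
called {\em bags}, such that every vertex and edge lies in a bag and the bags containing
a given vertex are consecutive. We also require that consecutive bags are incomparable
and meet in exactly $q$ vertices, and that there is a linkage $\cP$ of $q$ paths from
$W_0\cap W_1$ (the left) to $W_{l-1}\cap W_l$ (the right). Each member of $\cP$ then
meets each set $W_{i-1}\cap W_i$ once. The bags $W_1,\ldots,W_{l-1}$ are {\em inner}.
Let $Z$ be the set of vertices that form trivial members of $\cP$. Two members of $\cP$
are {\em adjacent in $W_i$} if $G[W_i]$ contains a $\cP$-path joining them.

Erginsoy~\cite{Erg} observed that condition (L6) of~\cite[Theorem 3.8]{KNTW1} fails as
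printed. We do not use that theorem, but derive what we need from earlier lemmas.

\begin{lemma}\label{hom}
For all $w,l$, every sufficiently large $6$-connected graph $G$ of tree-width at most $w$
with no $K_7$ minor has a linear decomposition with at least $l$ inner bags, $q\le w$,
and the following properties.
\begin{itemize}
\item[\rm(H1)] Some member of $\cP$ is non-trivial, and each non-trivial member has an
edge in every inner bag.
\item[\rm(H2)] Two members adjacent in one inner bag are adjacent in every inner bag.
\item[\rm(H3)] If $W_i$ is inner and a bridge of $G[W_i]\bs Z$ attaches to exactly one
member $P$, then $P$ is adjacent to at least four vertices of $Z$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $K_{6,6}$ has a $K_7$ minor, \cite[Lemma 3.1]{KNTW1} gives an arbitrarily long linear
decomposition with $q\le w$. Merging consecutive bags yields another linear decomposition.
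By~\cite[Lemma 3.4]{KNTW1}, a long enough sequence of subsets of a fixed finite set has a
stretch that splits into any prescribed number of intervals with equal unions. Apply this
to the sets of paths that have an edge in $W_i$. Merge each interval into one bag, merge
the rest into the first and last bags, and shorten $\cP$ accordingly. This gives the
second half of (H1).

Next apply Lemma~\ref{tutte} in each graph $G[W_i]\bs Z$. A set $Y$ as in that lemma has at
least four neighbors in $Z$, which gives (H3). A second round of merging gives (H2) and
preserves the other properties. Finally, if all paths were trivial, every inner bag would
contain a component of $G\bs Z$ with at least six neighbors in $Z$. As the decomposition
is long, this would give a $K_{6,6}$ minor.
\end{proof}

Adjacency defines a graph on the non-trivial members of $\cP$. Following~\cite{KNTW1}, we
call a component of this graph a {\em core}. Fix a core, call its members {\em rows}, and
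let $m$ be their number. Let $A$ be the set of vertices of $Z$ adjacent to a row; we call
them {\em poles}. Let $K_{(i)}$ consist of the parts of the rows in $W_i$ and the bridges
of $G[W_i]\bs Z$ that attach to them. Each $K_{(i)}$ is connected and contains a neighbor
of every pole, and $K_{(i)},K_{(j)}$ are disjoint if $|i-j|\ge2$.

Let $K=K_{(1)}\cup\cdots\cup K_{(l-1)}$. The {\em ends} of $K$ are the $2m$ ends of the
rows. Every other vertex of $K$ has all its neighbors in $V(K)\cup A$. Let $L$ be obtained
from $G$ by deleting those other vertices and the edges of $K$. A {\em return path} is a
path in $L\bs A$ from a left end to a right end.

\begin{hypothesis}\label{hyp}
The graph $G$ is $6$-connected, is not apex, and has no $\Km$ minor. We are given a linear
decomposition satisfying (H1)--(H3), with $l$ sufficiently large in terms of $q$, and a
core as above.
\end{hypothesis}

We assume this until Theorem~\ref{bounded}. For an interval $I$ of indices and a set $\cS$
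of rows, let $G(I,\cS)$ be obtained from $G$ by deleting $\bigcup_{i\in I}K_{(i)}$, except
for the ends of the rows in this union and the rows not in $\cS$. Part (b) below plays the
role of (L9) in~\cite{KNTW1}; a return lemma also appears in~\cite{Erg}.

\begin{lemma}\label{ret}
{\rm(a)} We have $2m+|A|\ge6$, and there are at least $6-m-|A|$ disjoint return paths.

{\rm(b)} Let $A'\subseteq A$, $|\cS|\ge2$ and $|\cS|+|A'|\le4$, and suppose there are at
least five inner bags on each side of $I$. Then $G(I,\cS)\bs A'$ contains two disjoint
paths from the left ends of the deleted parts of $\cS$ to their right ends.
\end{lemma}

\begin{proof}
A long stretch of $K$ is separated from the rest by $2m+|A|$ vertices. If a set $Y$ meets
all return paths, then $Y$, $A$ and the $m$ vertices of $K$ in a middle set
$W_{i-1}\cap W_i$ separate the two halves of $K$. This proves (a), by Menger's theorem.

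For (b), let $c$ be any vertex. Choose $K_{(i)}$ to the left of $I$ and $K_{(j)}$ to the
right, both avoiding $c$. They are joined by the rows outside $\cS$, through the poles
outside $A'$, and by the return paths from (a), extended along the rows. This gives at least
$6-|\cS|-|A'|\ge2$ connections that are disjoint outside $K_{(i)}\cup K_{(j)}$, and one of them
avoids $c$. Since $|\cS|\ge2$, some left end in question is joined to $K_{(i)}$ along its row
avoiding $c$, and likewise on the right. Thus no single vertex meets all the required paths.
\end{proof}

We construct minors by {\em sweeping}, a form of the token sliding used in~\cite{FKMPW}.
We travel from left to right, keeping {\em letters} on some rows, at most one per row.
A letter absorbs the part of the row over which it travels. We may
\begin{itemize}
\item start a letter on an empty row, or stop a letter;
\item replace a letter by another on the same row, which makes the two adjacent;
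\item move a letter to an adjacent empty row;
\item make a letter adjacent to the letter on an adjacent row, or to a pole adjacent to its row.
\end{itemize}
Each step takes place in its own bag, with unused bags in between, and the last two kinds
use (H2). A letter may be started more than once. Its branch set consists of everything it
absorbs, together with specified outside paths that make it connected.

When the rows in use form a path or a cycle, we record the state as a linear or cyclic
{\em word}. Letters can be shifted to any rows in the same order; in the cyclic case this
needs an empty row. So we can realize any sequence of words, none longer than the number of
rows, in which each word arises from the previous one by inserting, deleting or replacing one
letter. Consecutive letters of each word become adjacent, and so do a letter and its
replacement.

A pole adjacent to the last row may be put in the branch set of a letter. That letter then
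acts as the last letter of the word without occupying a row. It cannot be replaced there, but
it can move onto the last row when that row is empty. The same applies to the first row.
Finally, a {\em spare} letter $s$ is one that is made adjacent to several poles and is then
added to the branch set of one of them.

\section{Flattening the core}\label{s:flat}

\begin{lemma}\label{poles}
We have $|A|\le3$ and $m\ge2$. If $\cS$ is a connected proper subset of the core, then at most
two poles are adjacent to rows in $\cS$.
\end{lemma}

\begin{proof}
With four poles, sweep six letters one at a time, each replacing the previous one and each
made adjacent to all four poles. Use three as spares to make the poles pairwise adjacent.
The other three form a path, and we obtain $\Km$. So $|A|\le3$, and $m\ge2$ by
Lemma~\ref{ret}(a).

Suppose three poles are adjacent to rows in $\cS$. Let a letter $y$ visit them and then move to
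a row outside $\cS$ adjacent to $\cS$. Let letters $1,2,3$ succeed one another within $\cS$,
each made adjacent to $y$ and the three poles. Two spares make the poles pairwise adjacent,
and again we obtain $\Km$.
\end{proof}

\begin{lemma}\label{core}
The core is a path or a cycle of length at least five. The number of indices $i$ such that
$K_{(i)}$ contains a twist or a tunnel is bounded in terms of $q$.
\end{lemma}

\begin{proof}
Call a set $\cS$ of rows {\em mixing} if, on a long interval, a sweep within $\cS$ can
repeatedly do both of the following: carry two letters to any two rows in either order, and
hold three letters and make them pairwise adjacent. Suppose also that two disjoint outside
paths join the left ends of $\cS$ to the right ends. Assign them to the letters $1$ and $2$,
and use the sequence
\begin{equation}\label{mix}
12,\ 123,\ 423,\ 453,\ 456,\ 756,\ 716,\ 712,\ 12 .
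\end{equation}
All pairs but $37$ become adjacent, giving $\Km$. By Lemma~\ref{ret}(b), therefore, no set of
at most four rows is mixing.

A row with three of its neighbors is mixing, and so is a cycle. This proves the first statement.
A tunnel under $P$ lets the letter on $P$ travel along $Q_0$, while the bypassed part of $P$,
with $Q_1$ and $Q_2$, joins the other two rows. A twist lets two letters exchange rows. Hence
three rows with tunnels in many bags are mixing. So are two rows with twists in many bags,
together with a third row adjacent to one of them.

It remains to consider many twists when $m=2$. By Lemma~\ref{ret}(a) there are two poles and a
return path. Assign the return path to the letter $1$, and use
$$1,\ 1s,\ 1,\ 12,\ 32,\ 34,\ 54,\ 51,\ 1 .$$
The letters $1,\ldots,5$ form $K_5^-$. Using the twists, every letter visits both rows and
becomes adjacent to both poles. This gives $\Km$.
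\end{proof}

We pass to a long interval without twists and tunnels, merging the remaining bags into the first
and last bags. Hypothesis~\ref{hyp} is preserved. Each $\cP$-path of $K$ lies in one bag, and it
follows that $K$ has no twist or tunnel. Number the rows $P_1,\ldots,P_m$ along the core, and let
$P_i$ have left end $u_i$ and right end $v_i$.

\begin{lemma}\label{flat}
The graph $K$ can be drawn in a disk if the core is a path, and in a cylinder if it is a cycle,
as in Lemma~\ref{strip}.
\end{lemma}

\begin{proof}
All bridges are stable by (H3) and Lemma~\ref{poles}. Suppose $|X|\le3$ and a component $Y$ of
$K\bs X$ contains no end. Then three poles have neighbors in $Y$. A row meeting $Y$ contains two
vertices of $X$, so at most one row does. Hence there is a row $P$ such that every vertex of $Y$
lies on $P$ or in a bridge attaching to $P$. Then $P$ is adjacent to three poles, contrary to
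Lemma~\ref{poles}. Now Lemma~\ref{strip} applies.
\end{proof}

\section{Eliminating a pole over an inner row}\label{s:inner}

The {\em inner} rows are $P_2,\ldots,P_{m-1}$ if the core is a path, and all rows if it is a cycle.

\begin{lemma}\label{inner}
No pole is adjacent to an inner row.
\end{lemma}

\begin{proof}
Suppose that a pole $a$ is adjacent to an inner row $P_j$.

\medskip\noindent(1) {\sl No other pole is adjacent to an inner row.}

\smallskip\noindent
Suppose there is one. If the core is a cycle, cut it open so that the two rows concerned remain
inner; this is possible since $m\ge5$. In the linear words $1,12,132,142,152,1s2$ every letter can
visit all inner rows. The letters $1,\ldots,5$ form $K_5^-$, and we obtain $\Km$. This proves (1).

\medskip
Thus the other poles, which we call {\em hubs}, exist only when the core is a path, and all their
neighbors in $K$ lie on $P_1\cup P_m$. By Lemma~\ref{poles}, each of $P_1,P_m$ is adjacent to at most
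one hub. If the core is a cycle, renumber it so that $j=3$.

Let $\cS=\{P_{j-1},P_j,P_{j+1}\}$, let $I$ be the middle third of the indices, and let
$G^*=G(I,\cS)\bs a$. Let $s_1,s_2,s_3$ be the left ends of the deleted parts of these three rows,
in order, and let $T$ be the set of their right ends.

\medskip\noindent(2) {\sl No two disjoint paths of $G^*$ from $\{s_1,s_2,s_3\}$ to $T$ start and
finish in opposite orders.}

\smallskip\noindent
Otherwise assign them to letters $U,V$, and sweep $\cS$ over $I$ with
$$UV,\ U1V,\ 21V,\ 213,\ 23,\ 243,\ V43,\ V4U,\ VU .$$
All pairs but $14$ become adjacent. Each letter is the middle of a three-letter word or belongs to a
two-letter word, so it can visit $P_j$ and be made adjacent to $a$. This gives $\Km$ and proves (2).

\medskip
A {\em hook} is a pair of disjoint paths in $G^*$: a path $Q_1$ from $s_1$ to $s_3$ avoiding $T$, and
a path $Q_2$ from $s_2$ to $T$.

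\medskip\noindent(3) {\sl There is no hook.}

\smallskip\noindent
Otherwise let $X=V(Q_1)\cup\{s_2\}$. By Lemma~\ref{ret}(b), $G^*$ has two disjoint $X$--$T$ paths.
Augmenting $Q_2$ as in the proof of Menger's theorem, we find two such paths, each meeting $X$ only in
its first vertex, one of which starts at $s_2$. The other starts on $Q_1$, and can be extended along
$Q_1$ to either $s_1$ or $s_3$. One of these choices contradicts (2). This proves (3).

\medskip
Suppose first that the core is a path and no hub is adjacent to both $P_1$ and $P_m$. Let $b$ and $c$
be the hubs adjacent to $P_1$ and $P_m$, if they exist. Since $G\bs a$ is not planar,
Lemma~\ref{flat} and Theorem~\ref{two} give a cross in the society on $L\bs a$ with order
$$(b,u_1,\ldots,u_m,c,v_m,\ldots,v_1).$$
By symmetry, at least as many feet are left ends as right ends. Count feet at hubs as left feet, and
assign the letters $U,V$ to the two paths of the cross.

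If there are two left feet, moving the letters to $\cS$ on both sides of $I$ contradicts (2). If there
are three, they read $UVU$, and the same moves give a hook. If there are four, they read $UVUV$. There
are then at least four rows and hubs in total, so one of them lies outside $\cS$, say after it. Move
the first three letters to $\cS$. Move the fourth to that row or hub, carry it past $I$, and bring it
to $T$. This gives a hook.

In the remaining cases, either the core is a cycle or there is a single hub $b$, adjacent to both $P_1$
and $P_m$. If there is a return path, extend it within $K$ to a path $Q_2$ from $s_2$ to $T$ that stays
on $P_j$ for many bags before $I$. In those bags we can join $s_1$ to $s_3$ around the other side of the
core, through $b$ if it exists. This is a hook.

So there is no return path, and $L\bs a$ is the union of two societies that share at most $b$. Their
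orders are $(b,u_1,\ldots,u_m)$ and $(b,v_1,\ldots,v_m)$. They are not both rural, as $G\bs a$ is not
planar. By symmetry the first has a cross. Regard the rows as linearly ordered, with $b$ before $P_1$.
The argument for four left feet gives a hook, contrary to (3).
\end{proof}

\section{Strips and tubes}\label{s:strip}

\begin{lemma}\label{path}
If the core is a path, then $G$ has a $\Ke$ minor and a $\Kv$ minor.
\end{lemma}

\begin{proof}
We first find poles $a_1,a_2$ that are both adjacent to $P_1$, with $a_1$ also adjacent to $P_m$, after
reversing the numbering of the rows if necessary. Suppose some pole has a neighbor in the interior of a
bridge of $K$. By Lemma~\ref{inner} we have $m=2$, and that pole is adjacent to both rows. A second pole
exists by Lemma~\ref{ret}(a), as required.

Otherwise all neighbors of poles in $K$ lie on $P_1\cup P_m$. Let $n=|V(K)|$ and $n_i=|V(P_i)|$, and let
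$\alpha_i\le2$ be the number of poles adjacent to $P_i$. Lemma~\ref{flat} and Euler's formula give
$|E(K)|\le3n-n_1-n_m$. Hence
$$6(n-2m)\le 2|E(K)|+\alpha_1n_1+\alpha_mn_m\le 6n-(2-\alpha_1)n_1-(2-\alpha_m)n_m .$$
As the rows are long, $\alpha_1=\alpha_m=2$. Since $|A|\le3$, the required poles exist.

By Lemma~\ref{poles}, a third pole $a_3$, if there is one, has all its neighbors in $K$ on $P_m$. Consider
the society on $L\bs\{a_1,a_2\}$ with order
$$(u_1,\ldots,u_m,a_3,v_m,\ldots,v_1).$$
It is $4$-connected. Suppose it has a cross, and assign the letters $U,V$ to its paths. By symmetry, at
least as many feet are left ends as right ends. Count $a_3$ as a left foot if it is a foot. According as
there are four, three or two left feet, use
\begin{align*}
&UVUV,\ 1VUV,\ 12UV,\ 2UV,\ 23V,\ 3V,\ V;\\
&UVU,\ 1VU,\ 12U,\ 2U,\ 23U,\ 23,\ 3,\ V;\\
&UV,\ 1V,\ 2V,\ 2,\ 2U,\ 3U,\ VU .
\end{align*}
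In each case the five letters form $K_5^-$. Each is the first letter of some word, so it can be made
adjacent to $a_1$ and $a_2$. At the one-letter word we insert and delete a spare in front. This gives
$\Km$, a contradiction.

So the society is rural. Then the $4$-connected graph $J=G\bs\{a_1,a_2\}$ has a plane drawing that extends
the drawing of $K$ and has $P_1$ on a facial cycle $C$. As $J$ is $3$-connected, $B=J\bs V(C)$ is connected.
Since $G$ is not apex, each $a_i$ has a neighbor $w_i$ in $B$. Let
$K^\circ=K_{(3)}\cup\cdots\cup K_{(l-3)}$. The cycle $C$ meets $K^\circ$ either only in $P_1$, or precisely
in $P_1$ and $P_m$. The second case occurs only if $a_3$ does not exist and there is no return path, and
then $m\ge4$ by Lemma~\ref{ret}(a).

We sweep $K^\circ$, leaving $P_m$ unused in the second case. The part of $C$ outside the rows in use is
assigned to a letter $x$, which starts and finishes on $P_1$. Use the sequences
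\begin{align}
&xh,\ 1h,\ 2h,\ 3h,\ xh,\ sxh,\ xh;\label{e1}\\
&xh,\ 1h,\ 2h,\ y2h,\ yxh,\ xh,\ sxh,\ xh.\label{e2}
\end{align}
Every letter but $h$ comes first in some word and is made adjacent to $a_1,a_2$. We now do the same for $h$.

In the second case $w_1,w_2\notin V(K^\circ)$. Take shortest paths in $B$ from them to $K^\circ$, and add these
to $h$. They end at left or right ends of the rows $P_2,\ldots,P_{m-1}$ of $K^\circ$, where $h$ can collect them
in the first and last few bags. At least three rows are in use, so both sequences can be realized.

In the first case $h$ visits $P_m$ and becomes adjacent to $a_1$, and also to $a_2$ if $a_2$ is adjacent to
$P_m$. If it is not, add to $h$ a shortest path in $B$ from $w_2$ to $K^\circ$. By symmetry this path arrives at
the left; if it arrives from $a_3$, we can choose its last edge there. Now $h$ is not needed on the right. We
stop it before the first three-letter word, so that two rows suffice.

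After~(\ref{e1}) the letters $x,1,2,3$ form a cycle, all adjacent to $h$. With $a_1,a_2$ and the spare this gives
$\Ke$. After~(\ref{e2}) the branch sets of $x,1,2,h,a_1,a_2$ form $K_6$, and $y$ is adjacent to $2,x,a_1,a_2$.
This gives $\Kv$.
\end{proof}

\begin{lemma}\label{cycle}
If the core is a cycle, then $G$ has a $\Ke$ minor and a $\Kv$ minor.
\end{lemma}

\begin{proof}
We have $m\ge5$, and $A=\emptyset$ by Lemma~\ref{inner}. The core is mixing, so by~(\ref{mix}) there are no two
disjoint return paths. Hence $L=L_1\cup L_2$, where $L_1$ contains the left ends, $L_2$ contains the right ends, and
$X=V(L_1)\cap V(L_2)$ has at most one element. Regard $L_1$ and $L_2$ as societies on these ends. Since $G\bs X$ is
not planar, we may assume that $L_1\bs X$ is not rural. By Theorem~\ref{two} it has a cross.

As in~\cite{KNTW1}, the society $L_2$ is not rural either. Otherwise $L_2\cup K_{(2)}\cup\cdots\cup K_{(l-1)}$ could
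be drawn in a disk with $m$ vertices on the boundary. All its other vertices have degree at least six, except possibly
the vertex in $X$, which we discard if it is isolated. This contradicts Theorem~\ref{iso}. Only the vertex in $X$ can be
separated from the right ends by three vertices of $L_2$. So $L_2$ has a cross by Theorem~\ref{two}, and it is disjoint
from the first cross.

Assign $U,V$ to the left cross and $p,r$ to the right cross. Begin with the cyclic words
$$UVUV,\ UxVUV,\ UxyUV,\ UxyzV .$$
These make all pairs among $U,V,x,y,z$ adjacent except $xz$. Continue with one of
\begin{align*}
&pxyzV,\ pxyzr,\ pryzr,\ prypr,\ prpr;\\
&UpyzV,\ rpyzV,\ rprzV,\ rprpV,\ rprp .
\end{align*}
Since $m\ge5$, the last word can be rotated onto the feet of the right cross. In the first case all pairs but $xz$ and
$Ur$ become adjacent. In the second case all pairs but $xz$ and $xr$ do.
\end{proof}

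Both $\Ke$ and $\Kv$ are subgraphs of $\Km$. Thus Lemmas~\ref{hom}, \ref{core}, \ref{path} and~\ref{cycle} prove the
following.

\begin{theorem}\label{bounded}
For every $w$, every sufficiently large $6$-connected graph of tree-width at most $w$ is apex or has both a $\Ke$ minor and
a $\Kv$ minor.
\end{theorem}

\section{Patterns on a society}\label{s:pat}

An {\em outer graph} for a society $(G,\Omega)$ is a graph drawn in a disk, with $V(\Omega)$ on the boundary in order, and
otherwise disjoint from $G$. The society is {\em productive} if each of $\Ke,\Kv$ is a minor of the union of $G$ with some
outer graph.

A {\em pattern} is a word together with a list of adjacencies between letters. A society {\em exhibits} the pattern if the
following holds after adding some non-crossing outer edges. There are disjoint connected sets, one for each letter, that are
adjacent as listed. Moreover, there are vertices $z_1,z_2,\ldots$ of $V(\Omega)$, in cyclic order and incident with a common
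region of the outer disk, such that $z_i$ belongs to the set named by the $i$th letter of the word.

\begin{lemma}\label{pat}
A society that exhibits one of the following patterns is productive:
\begin{itemize}
\item[\rm(P1)] the word $ABACABC$;
\item[\rm(P2)] the word $ABCDEC$, with adjacencies $AD,BE,AE,BD$;
\item[\rm(P3)] the word $ABCDEC$, with adjacencies $AD,BE$, and a further set $F$ adjacent to all five letters;
\item[\rm(P4)] the word $ABABCDC$, with adjacencies $AD,BD$.
\end{itemize}
\end{lemma}

\begin{proof}
Join cyclically consecutive vertices $z_i$ by outer edges. We write $x[ijk]$ for a new vertex $x$ joined to $z_i,z_j,z_k$.
All the additions below can be drawn inside the cycle just formed.

(P1) Add $w[12]$, $x[234]$, $y[456]$, $t[671]$ and the cycle $wxyt$. Adding $wy$ leaves only $wC,xt$ missing. Adding $xt$
instead leaves only $wC,wy$ missing.

(P2) The five letters form $K_5$. Adding $x[1234]$, $y[4561]$ and $xy$ leaves $xE,yB$ missing. Adding $x[12345]$, $y[561]$ and
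$xy$ leaves $yB,yD$ missing.

(P3) Adding the edge $z_2z_4$ and $x[45612]$ leaves $AE,xF$ missing. Alternatively, merge $B$ with $E$ and add $x[1234]$,
$y[4561]$ and $xy$. This leaves $xF,yF$ missing.

(P4) The four letters form $K_4$. Add $x[3456]$ and $y[6712]$. Adding $w[236]$, $wx$ and $wy$ leaves $xy,wC$ missing. Adding
$w[23]$ and the triangle $wxy$ leaves $wC,wD$ missing.
\end{proof}

We recall four configurations from~\cite{KNTW2}, allowing $\Omega$ to be reversed. The symbol $u\Omega v$ denotes the closed
interval of $\Omega$ from $u$ to $v$, and $P_i$ denotes a bump with ends $u_i,v_i$.

{\em Three crossed paths} are disjoint bumps $P_1,P_2,P_3$ whose ends occur in the order $u_1,u_2,u_3,v_1,v_2,v_3$.

A {\em gridlet} consists of disjoint bumps $P_1,\ldots,P_4$ whose ends occur in the order
$u_1,u_2,u_3,v_2,u_4,v_1,v_4,v_3$ or $u_1,u_2,u_3,u_4,v_2,v_1,v_4,v_3$. The exception $v_2=u_4$ is allowed.

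A {\em separated doublecross} consists of disjoint bumps $P_1,\ldots,P_4$, whose ends occur in the order
$u_1,u_2,v_1,v_2,u_3,u_4,v_3,v_4$, and a path $Q$. One end of $Q$ is in $(V(P_1)\cup v_4\Omega u_2)-\{u_2,v_1,v_4\}$, the other
is in $(V(P_3)\cup v_2\Omega u_4)-\{v_2,v_3,u_4\}$, and $Q$ is otherwise disjoint from the bumps.

A {\em turtle} consists of disjoint subgraphs $P_1,P_2,M$ and two paths $Q_1,Q_2$, where $u_1,u_2,v_1,v_2,u_3,v_3$ occur in this
order. Either $M$ is a bump from $u_3$ to $v_3$ and $Y=\emptyset$, or $M$ is the union of internally disjoint bumps from $u_3$ to
$x$ and from $v_3$ to $y$, where $x,y\in u_3\Omega v_3$ and $Y$ is the subinterval with ends $x,y$. The path $Q_i$ runs from
$u_3\Omega v_3-Y-\{u_3,v_3\}$ to a vertex $q_i\in(V(P_1\cup P_2)\cup v_3\Omega u_3)-\{u_3,v_3\}$, and is internally disjoint from
$P_1,P_2,M$ and $V(\Omega)$. The vertices $q_1,q_2$ are distinct, and neither $V(P_1)\cup v_3\Omega u_1$ nor
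$V(P_2)\cup v_2\Omega u_3$ contains both.

\begin{lemma}\label{conf}
A society with a gridlet, a separated doublecross or a turtle is productive.
\end{lemma}

\begin{proof}
In a gridlet, join $v_2$ to $u_4$ by an outer edge if they differ. Then $A=P_2\cup P_4$, $B=P_3$ and $C=P_1$ exhibit (P1).

In a separated doublecross, join each end of $Q$ that is not on $P_1\cup P_3$ to $u_1$ or $u_3$, respectively, by an outer edge.
Add the outer edge $v_2u_3$. The paths $P_1,P_2,P_4,P_3$, as $A,B,C,D$, exhibit (P4) at $u_1,u_2,v_1,v_2,u_4,v_3,v_4$.

In a turtle, let $C$ be $M$, with the outer edge $xy$ if needed. Let $D$ be the union of $Q_1\bs q_1$ and $Q_2\bs q_2$, with an outer
edge between their first vertices if these differ. Each $q_i$ not on $P_1\cup P_2$ can be joined by an outer edge to an end of $P_1$
or $P_2$ that is next to it among the six ends. By the condition on $q_1,q_2$, this can be done without crossings so that one of them
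is attached to $A=P_1$ and the other to $B=P_2$. We obtain (P4).
\end{proof}

\section{Three crossed paths}\label{s:three}

\begin{theorem}\label{three}
Let $(G,\Omega)$ be a $6$-connected society with three crossed paths. Then it is productive, or $G$ can be drawn in a M\"obius band
with $V(\Omega)$ on the boundary in order.
\end{theorem}

\begin{proof}
Suppose the society is not productive. Fix the six ends. A {\em triple} is any choice of three crossed paths $P_1,P_2,P_3$ with these
ends. Given a triple, let $\cP$ be the linkage consisting of its paths and the remaining vertices of $V(\Omega)$.

The six ends divide those remaining vertices into six {\em gaps}. For $\{i,j,k\}=\{1,2,3\}$, the two gaps lying between an end of $P_j$
and an end of $P_k$ are the {\em $i$-gaps}. Let $\Phi_i$ be the cycle formed by $P_j$, $P_k$ and two paths of outer edges running through
the $i$-gaps. In the natural drawing of the triple in a M\"obius band, the three regions are bounded by $\Phi_1,\Phi_2,\Phi_3$.
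Statements (1) and (2) hold for every triple.

\medskip\noindent(1) {\sl No $\cP$-path joins an $i$-gap to $P_i$, or to a $j$-gap with $j\ne i$.}

\smallskip\noindent
A path of the first kind gives (P1), with $A$ containing $P_i$ and the path. The second kind reduces to the first, because each $j$-gap is
next to an end of $P_i$ and we may add an outer edge.

\medskip\noindent(2) {\sl There are no two disjoint $\cP$-paths whose ends alternate on $\Phi_i$, with at most two of these ends on each of
$P_j,P_k$.}

\smallskip\noindent
Otherwise we can delete one edge from each of the two outer paths of $\Phi_i$ so that each remaining component contains exactly two of the
four ends. Split each component between those two ends. The four pieces and $C=P_i$ exhibit (P2).

\medskip
We next consider reroutings of $P_1$; the other indices are symmetric. Let $S$ consist of $V(P_2\cup P_3)$ and the gaps. Its two {\em sides}
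are $V(P_2)$ with the $3$-gaps, and $V(P_3)$ with the $2$-gaps. They lie on $\Phi_3$ and $\Phi_2$, respectively.

A {\em split} consists of two paths $L_1,L_2$ and two non-empty connected sets $U_1,U_2$, all four disjoint from each other and from $S$.
Here $L_1$ runs from a vertex $x_1$ to $u_1$, and $L_2$ from a vertex $x_2$ to $v_1$. Each of $x_1,x_2$ has a neighbor in each of $U_1,U_2$.
Thus we obtain a triple by routing $P_1$ along $L_1,L_2$ and through either $U_1$ or $U_2$. An {\em exit} of $U_r$ is a path from $U_r$ to $S$
that is otherwise disjoint from the split and from $S$. By (1), no exit ends in a $1$-gap.

\medskip\noindent(3) {\sl The sets $U_1$ and $U_2$ do not have disjoint exits ending on the same side.}

\smallskip\noindent
Otherwise route $P_1$ through $U_2$. The exit of $U_2$ gives a $\cP$-path starting strictly between $x_1$ and $x_2$. The exit of $U_1$ gives a
$\cP$-path starting at $x_1$, and also one starting at $x_2$. One of these two, together with the first path, contradicts (2).

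\medskip
A {\em fork} is a split together with a path $L_3$, disjoint from it, from a vertex $x_3$ to a vertex $y\in S$. We require that $L_3$ meets $S$
only in $y$, and that $x_3$ has a neighbor in each of $U_1,U_2$. The paths $L_1,L_2,L_3$ are the {\em legs}, and may be trivial. The next argument
shortens legs as in the tripod arguments of~\cite{KNTW2,RST}.

\medskip\noindent(4) {\sl There is no fork.}

\smallskip\noindent
Choose a fork whose legs have as few vertices as possible. Consider a path $R$ from $U_r$ to a leg or to $S$ that avoids $x_1,x_2,x_3$ and has no
internal vertex in the fork or in $S$. It cannot end on a leg. If it did, we could add the interior of $R$ to $U_r$, and the part of the leg before
the end of $R$ to $U_{3-r}$, obtaining a fork with shorter legs.

By connectivity such a path $R$ exists. By symmetry it starts in $U_1$, and it ends at some $z\in S-\{y\}$. By (3), $y$ and $z$ lie on different sides.
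If we route $P_1$ through $U_2$, there is a $\cP$-path from $y$ to $z$ through $U_1$. So by (1) neither lies in a gap, and we may assume that $y\in V(P_2)$
and $z\in V(P_3)$. Add the interior of $R$ to $U_1$. The legs are unchanged, and hence still minimum.

The set $\{x_1,x_2,x_3,z\}$ does not separate $U_1\cup U_2$ from $V(\Omega)$. Hence there is a second such path $R'$, ending at some $z'\in S-\{y,z\}$.
By (3), $z'$ is not on the side of $y$, and so it is on the side of $z$. By (3) again, $R'$ starts in $U_1$. As before, (1) gives $z'\in V(P_3)$.

Route $P_1$ through $U_2$ and split it between $x_1$ and $x_2$. Split $P_3$ between $z$ and $z'$. These four pieces and $C=P_2$ exhibit (P3), with $F$
consisting of $U_1$, $L_3\bs y$ and the interior of $R'$. This proves (4).

\medskip
By Lemma~\ref{tutte} we can now choose the triple so that all $\cP$-bridges are stable.

\medskip\noindent(5) {\sl Every bridge has all its attachments on one cycle $\Phi_i$.}

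\smallskip\noindent
By (1), a counterexample $B$ has no attachment in a gap, and attaches to all three paths. It has at least six attachments. If two of the paths each contain
two of them, we obtain (P3). So we may assume that $B$ has exactly one attachment $y$ on $P_2$, exactly one attachment $z$ on $P_3$, and at least four on $P_1$.
Let $x_1,x_2$ be the extreme ones on $P_1$.

Since $\{x_1,x_2,y,z\}$ does not separate the interior of $B$ from $V(\Omega)$, another bridge $B'$ attaches to an internal vertex of $x_1P_1x_2$. Being stable,
$B'$ has an attachment $y'\in S$. Let $U_1$ be the interior of $B$, and let $U_2$ be the union of the interiors of $x_1P_1x_2$ and $B'$. These sets and the rest of
$P_1$ form a split. By symmetry $y'$ is on the side of $y$. If $y'\ne y$ this contradicts (3), and if $y'=y$ it contradicts (4). This proves (5).

\medskip
Assign each bridge to one cycle $\Phi_i$ containing its attachments. The bridges assigned to $\Phi_i$, with the vertices of $\Phi_i$ in their cyclic order, form a
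$4$-connected society. If all three societies are rural, we obtain the desired drawing. So by Theorem~\ref{two} we may assume that one of them has a cross $Q_1,Q_2$.
By (2), at least three of its feet lie on one path, say $P_1$.

Suppose all four do. By stability there is a path in one of the assigned bridges from the interior of $Q_1$ or $Q_2$ to $S$. A shortest such path lets us redirect one
of $Q_1,Q_2$, so that exactly three feet lie on $P_1$. We may therefore assume that $Q_1$ has ends $x_1,x_2$ on $P_1$, and that $Q_2$ runs from an internal vertex $p$
of $x_1P_1x_2$ to a vertex $y\in S$.

The bridge containing $Q_1$ is stable. So it contains a path $R$ from the interior of $Q_1$ to $V(Q_2\bs p)\cup S$, with no internal vertex in $V(\cP)$, $Q_1$ or $Q_2$.
The interiors of $Q_1$ and $x_1P_1x_2$, with the rest of $P_1$, form a split. If $R$ avoids $Q_2$, then $R$ and $Q_2$ are disjoint exits ending on the same side, contrary
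to (3). If $R$ ends at a vertex $x_3$ of $Q_2$, add the interiors of $R$ and $pQ_2x_3$ to the two sets. This gives a fork with third leg $x_3Q_2y$, contrary to (4).
\end{proof}

\section{Using a planar wall}\label{s:wall}

We use the terms wall, height, perimeter and compass as in~\cite{KNTW2}. A wall is {\em flat} if its compass has no two disjoint paths joining diagonally opposite corners.

\begin{theorem}[Giannopoulou and Thilikos~\cite{GT}]\label{wall}
Let $H$ be a non-planar graph that can be made planar by deleting $\alpha$ vertices. For every $h$, every graph $G$ of sufficiently large tree-width with no $H$ minor has a
set $X$ of fewer than $\alpha$ vertices such that $G\bs X$ has a flat wall of height $h$.
\end{theorem}

In a $4$-connected graph, the compass of a flat wall can be drawn in a disk bounded by the perimeter~\cite[Lemma 2.3]{KNTW2}.

A society $(G_0,\Omega_0)$ is a {\em planar truncation} of $(G,\Omega)$ if $G=G_0\cup R$, where $V(G_0)\cap V(R)=V(\Omega_0)$ and $R$ is drawn in an annulus with $\Omega$ on one
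boundary curve and $\Omega_0$ on the other. The two curves may touch. The society $(G,\Omega)$ is {\em $s$-nested} if there is such an $R$ with $s$ disjoint cycles going around the
annulus. It is {\em $k$-cosmopolitan} if, in every planar truncation, at least $k$ vertices of $V(\Omega_0)$ have at least two neighbors in $V(G_0)$.

\begin{theorem}[{\cite[Theorem 1.8]{KNTW2}}]\label{soc}
There is an integer $k$ such that, for every $s$, every $6$-connected $s$-nested $k$-cosmopolitan society satisfies one of the following. It becomes rural after deleting a vertex; it
becomes rural after deleting the edges of a triangle; or it has an $s$-nested planar truncation with three crossed paths, a gridlet, a separated doublecross or a turtle.
\end{theorem}

A {\em railed annulus} in a plane graph consists of disjoint concentric cycles $C_1,\ldots,C_p$, listed from the outside in, and disjoint paths from $C_1$ to $C_p$, called {\em rails},
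each of which meets each cycle in a path.

\begin{lemma}[{see \cite[Lemma 2.2]{Erg}}]\label{rail}
For every $r$ there is an $s$ with the following property. If a plane graph has $s$ disjoint concentric cycles and $s$ disjoint paths from the first to the last, then strictly between these
two cycles it has a railed annulus, concentric with them, with $r$ cycles and $r$ rails.
\end{lemma}

\begin{theorem}[Golovach, Stamoulis and Thilikos~\cite{GST}]\label{comb}
For every $k$ there are integers $p$, odd, and $q$ with the following property. Let part of a graph be drawn in a closed annulus $\Delta$, the rest attaching only to the boundary. Let $\Delta$
be bounded by the first and last cycles of a railed annulus with $p$ cycles and $q$ rails. Let $\cP$ be a linkage of at most $k$ paths with no end in $\Delta$. Then there is a linkage with the
same pairs of ends that is contained in $\cP$ outside $\Delta$, and is contained in the rails in the annulus spanned by the three middle cycles.
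\end{theorem}

This theorem lets us replace outer graphs by parts of $G$. Combing is also used together with Theorem~\ref{soc} in~\cite{Erg}.

\begin{lemma}\label{transfer}
There is an integer $r$ with the following property. Let $X\subseteq V(G)$ with $|X|\le1$. Let part of $G\bs X$ be drawn in a disk, the rest attaching only to the boundary, and let the drawing
contain a railed annulus with $r$ cycles and $r$ rails. If $X=\{a\}$, assume that for each face of the railed annulus between $C_i$ and $C_{i+1}$ there is a path from $a$, through the interior
of that face, to an internal vertex of its side on $C_i$.

Let $G'$ be obtained from $G$ by replacing the part strictly inside $C_r$ by any plane graph, whose vertices may be joined to $X$. Then every connected minor of $G'$ on seven vertices is a minor
of $G$.
\end{lemma}

\begin{proof}
Take a minimal subgraph $M$ of $G'$ with the given minor. Let $B$ consist of $X$ and the vertices of $M$ of degree other than two. The sizes of $B$ and of its neighborhood in $M$ are bounded by an
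absolute constant, and $M\bs B$ is a linkage of bounded size. Let $p,q$ be as in Theorem~\ref{comb}. If $r$ is large, some $p$ consecutive cycles among the outer half span an annulus that avoids $B$
and its neighbors in $M$. Apply the theorem there, with $q$ of the rails. We may then assume that $M$ meets the middle cycle $C$ of this annulus only by crossing it along at most $q$ rails.

The part of $M\bs X$ inside $C$ is a subdivision of a plane graph $M_0$ of bounded size. The vertices of $M_0$ include the crossing points, which lie on the boundary of the disk, and the neighbors of
$X$ in that part. The inner half of the railed annulus contracts in $G$ to a large cylindrical grid. If $X=\{a\}$, the hypothesis lets us do this so that $a$ is adjacent to every vertex of the grid off
its innermost cycle.

For large $r$ this grid has an $M_0$ minor in which the boundary vertices are attached to the prescribed rails. Indeed, use the first cycles to route these rails, in order, to one side of a large square
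subgrid, and draw $M_0$ in that subgrid. Replacing the part of $M$ inside $C$ by this minor proves the lemma.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{main}.}
Let $H$ be $\Ke$ or $\Kv$, and let $G$ be a $6$-connected graph that is not apex and has no $H$ minor. By Theorem~\ref{bounded} it suffices to bound the tree-width of $G$, so suppose that it is large.
Let $k,r,s$ be as in Theorem~\ref{soc} and Lemmas~\ref{transfer} and~\ref{rail}. Let $t$ be large in terms of these, and let $h$ be large in terms of $t$.

Deleting two vertices makes $H$ planar. By Theorem~\ref{wall} and the remark after it, there is a set $X$ with $|X|\le1$ such that $G\bs X$ has a wall of height $h$ whose compass is drawn in a disk. The
perimeter of each subwall bounds a smaller disk.

Suppose first that $X=\{a\}$, and that $a$ has a neighbor in the disk of every subwall of height $t$. Choose in the wall a railed annulus with $r$ cycles and $r$ rails, spaced so widely that each of its
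faces contains such a disk. The hypothesis of Lemma~\ref{transfer} then holds. Delete from $G\bs a$ everything strictly inside $C_r$. The resulting society on $C_r$ is $4$-connected and is not rural, so it
has a cross, with feet $y_1,\ldots,y_4$ in order.

Inside $C_r$ draw a cycle $y_1'y_2'y_3'y_4'$ and the edges $y_iy_i'$. Inside this cycle draw a cycle $z_1z_2z_3z_4$ with the diagonal $z_1z_3$, and join $z_i$ to $y_i'$ and $y_{i+1}'$, indices modulo four.
Join $a$ to all new vertices. The two paths of the cross, extended to the vertices $y_i'$, form with $z_1,\ldots,z_4$ and $a$ a $\Km$ minor. By Lemma~\ref{transfer}, $G$ has an $H$ minor, a contradiction.

Hence there is a subwall of height $t$ whose disk contains no neighbor of $X$. Choose in it a large central subwall surrounded by $s$ disjoint cycles, and let $D$ be the part of $G$ drawn in the disk of the
central subwall. Deleting the interior of this disk from $G$ leaves a $6$-connected $s$-nested society $(J,\Omega)$ on its perimeter.

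We check, as in~\cite{KNTW2}, that this society is $k$-cosmopolitan. Let $(G_0,\Omega_0)$ be a planar truncation. The rest of $G$ is a graph $D_0\supseteq D$, drawn in a disk with $V(\Omega_0)$ on the boundary.
By Theorem~\ref{iso}, $\ell=|V(\Omega_0)|$ is large. Let $n=|V(D_0)|$, and let $b$ be the number of vertices of $V(\Omega_0)$ with at least two neighbors in $V(G_0)$. Add to $D_0$ a vertex adjacent to all of
$V(\Omega_0)$. In the resulting planar graph all but at most $b$ vertices of $D_0$ have degree at least six. Thus $6(n-b)+\ell\le6(n+1)-12$, and so $b>\ell/6\ge k$.

Now apply Theorem~\ref{soc}. In its first outcome $G$ is apex. In the second, $G$ has at most $3|V(G)|-3$ edges, contrary to its minimum degree. So $(J,\Omega)$ has an $s$-nested planar truncation $(G_0,\Omega_0)$
with one of the four configurations. This society is $6$-connected. It cannot be drawn in a M\"obius band with $\Omega_0$ on the boundary, for then $G$ would be projective planar and would again have at most
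$3|V(G)|-3$ edges. By Lemma~\ref{conf} and Theorem~\ref{three}, it is productive.

Let $D_0$ be as above. Together with the annulus witnessing that $(G_0,\Omega_0)$ is $s$-nested, it is drawn in a disk, in which $s$ disjoint cycles surround $D_0$. There are $s$ disjoint paths between the first and last
of these cycles. Otherwise, by the planar form of Menger's theorem, a closed curve surrounding $D_0$ would meet the drawing in fewer than $s$ vertices and nowhere else, and Theorem~\ref{iso} would bound the size of $D$.

By Lemma~\ref{rail}, a railed annulus with $r$ cycles and $r$ rails surrounds $D_0$. Since $(G_0,\Omega_0)$ is productive, replacing $D_0$ by a suitable outer graph produces an $H$ minor. By Lemma~\ref{transfer}, applied with
the empty set in place of $X$, the graph $G$ has an $H$ minor. This contradiction completes the proof.\hfill$\square$

\end{document}
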